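\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\title[Quasisymmetric mappings on planar Brownian motion]{Quasisymmetric mappings on the trace and the graph of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\Cdimh}{\mathcal{C}dim_H}

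\begin{document}
\begin{abstract}
We prove that the trace and the graph of planar Brownian motion are almost surely minimal for conformal dimension: no quasisymmetry, into any metric space, takes either of them to a set of Hausdorff dimension less than two. This remains true if the path is perturbed by any function which is H\"older continuous with an exponent larger than $1/2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\eta$ be a \emph{distortion function}, that is, a homeomorphism of $[0,\infty)$. An injection $f\colon X\to Y$ between metric spaces is an \emph{$\eta$-quasisymmetry} if
\begin{equation*}
    d_Y(f(x),f(y))\leq \eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)d_Y(f(x),f(z))
\end{equation*}
whenever $x,y,z\in X$ and $x\neq z$. When $\eta$ need not be named, we speak of a \emph{quasisymmetry}. By a \emph{power distortion function} we mean one of the form
\begin{equation}\label{eq-power}
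    \eta(t)=C_0\max\{t^{\beta},t^{1/\beta}\},\qquad C_0\geq 1,\quad 0<\beta\leq 1.
\end{equation}
A quasisymmetry distorts shapes by a bounded amount at each scale. The distortion can build up over many scales, however, and in this way it can change the Hausdorff dimension of a space.

\subsection{Conformal dimension}
The part of the dimension which cannot be removed is measured by the \emph{conformal dimension} of Pansu \cite{Pansu},
\begin{equation*}
    \Cdimh X\coloneqq\inf\{\dimh f(X)\colon f\text{ is a quasisymmetry on }X\}.
\end{equation*}
One calls $X$ \emph{minimal} if $\Cdimh X=\dimh X$. We refer to \cite{MackayTyson} for the general theory.

It matters that the target of $f$ is an arbitrary metric space. Quasiconformal maps of the plane preserve the class of sets of dimension two \cite{GehringVaisala}, but a quasisymmetry into a metric space can take a planar set of positive area to a set of arbitrarily small dimension \cite{Romney}. Qiu and Wang \cite{QiuWang} have recently shown that every locally finite measure on a doubling space can be compressed in this way. A proof of minimality therefore cannot rest on the typical points of one fixed measure. It has to take exceptional points into account, and the map decides which ones.

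\subsection{Conformal dimension of random sets}
Rossi and Suomala \cite{RossiSuomala} proved that fractal percolation is not minimal. Binder, Hakobyan and Li \cite{BHL} proposed the general problem of deciding which natural stochastic objects are minimal, and showed that the graph of one-dimensional Brownian motion is, with conformal dimension $3/2$. Their proof uses a product-like structure on the graph which comes from local times. Miller and Tian found that the Brownian sphere \cite{MTsphere} and the Brownian tree \cite{MTtree} have conformal dimensions $2$ and $1$, so neither is minimal.

The work closest to ours is that of Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{AEP}. They proved minimality for fat fractal percolation, in which the retention probabilities tend to one. For dense fractal percolation, in which the number of subcubes grows from step to step, they proved minimality among maps with a power distortion function. Their key idea is to fix $\eta$ and a target dimension first, and only then to search the random set, by a branching argument, for a Cantor set which withstands all $\eta$-quasisymmetries. In this paper we use this idea to determine the conformal dimension of planar Brownian motion.

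\section{The Brownian trace and the Brownian graph}

\subsection{The trace}
Let $B=(B_t)_{t\geq 0}$ be a standard Brownian motion in $\R^2$ started at the origin. The \emph{trace} $B([0,1])$ almost surely has Hausdorff dimension two and zero area, see \cite{MortersPeres}. It is a continuum, so its conformal dimension lies in $[1,2]$. As far as we know, neither bound has been improved before.

\begin{question}
    Is the trace of planar Brownian motion minimal for conformal dimension?
\end{question}

There is evidence in both directions. Peres \cite{Peres} showed that the trace hits fixed sets with the same probability, up to constants, as the dyadic fat fractal percolation with retention probabilities $n/(n+1)$, and the latter is minimal by \cite{AEP}. This comparison, however, gives no information about maps which depend on the path. In the other direction, the trace has cut points \cite{Burdzy}, and an abundance of local cut points is a common reason for conformal dimension one \cite{Carrasco}. Also, a planar set of zero area carries no measure which gives mass $O(r^2)$ to all discs of radius $r$, so the usual modulus criterion for minimality \cite[Proposition 4.1.8]{MackayTyson} does not apply. Our first main result answers the question.

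\begin{theorem}\label{thm:main1}
    Almost surely, for every non-degenerate compact interval $I\subset[0,\infty)$,
    \begin{equation*}
        \Cdimh B(I)=\dimh B(I)=2.
    \end{equation*}
\end{theorem}

\subsection{The graph}
The \emph{graph} $\{(B_t,t)\colon t\in[0,1]\}\subset\R^3$ is a Jordan arc, again of Hausdorff dimension two. Planar Brownian motion does not hit fixed points, so the local times used in \cite{BHL} are not available for it.

\begin{question}
    Does the minimality of the Brownian graph extend from the line to the plane?
\end{question}

Identify $\R^2$ with $\R^2\times\{0\}\subset\R^d$. The graph is then the trace of $B+\psi$ for the drift $\psi(t)=(0,0,t)$. Our second main result covers all sufficiently regular drifts at once, including those which depend on $B$.

\begin{theorem}\label{thm:main2}
    Almost surely, for every non-degenerate compact interval $I\subset[0,\infty)$, every $d\geq 2$ and every $\psi\colon I\to\R^d$ which is H\"older continuous with some exponent $\gamma>1/2$,
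    \begin{equation*}
        \Cdimh (B+\psi)(I)=\dimh (B+\psi)(I)=2.
    \end{equation*}
    In particular, the graph of planar Brownian motion is almost surely minimal.
\end{theorem}

The choice $\psi=-B$ shows that $1/2$ cannot be replaced by a smaller number. Our method is specific to the plane, and we make no claim about Brownian motion in three or more dimensions.

\subsection{On the proofs}
We follow the plan of \cite{AEP}. Given $\eta$ and $\alpha<2$, we find in the trace a Cantor set whose pieces satisfy
\begin{equation}\label{eq-sketch}
    (\operatorname{diam} f(Q))^{\alpha}\leq\sum_{Q'\text{ a child of }Q}(\operatorname{diam} f(Q'))^{\alpha}
\end{equation}
for every $\eta$-quasisymmetry $f$. This yields a Frostman measure on the image. For fat percolation, \eqref{eq-sketch} is obtained by keeping all but one of the subcubes at each step.

A Brownian path which makes $K$ excursions in a disc also visits all cells of a fine grid there, with high probability, when $K$ is large. The difficulty is to keep $K$ large at later steps. It is familiar from the study of thick points and cover times \cite{DPRZ,BeliusKistler} that the \emph{height} $\sqrt K$ evolves across scales like a branching random walk with centred Gaussian steps, killed at zero. Thus about half of the children lose height, and $f$ might concentrate the right-hand side of \eqref{eq-sketch} on them.

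Planar duality prevents this. Suppose that the changes in height form an array $(a_v)$, and give the cell $v$ the weight $e^{\theta a_v}$. The weighted moduli of crossings for $a$ and $-a$ have product at least one. For a centred Gaussian array, the modulus is therefore at least one with probability at least $1/2$, whatever $\theta$ and the covariance are. This use of duality and sign symmetry is taken from the work of Biskup, Ding and Goswami \cite{BDG} on resistances in the Gaussian free field. Since $\alpha<2$, we have room to pass to a slightly smaller disc in which the favourable event occurs, separately for each $\theta$ in a finite set. For a given $f$ we then optimize over $\theta$, as in the survival criterion for a branching random walk with a barrier \cite{BLSW}. The result is a random line of descent along which the height drifts upwards and the $f$-diameters stay large compared with the mass.

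After $n$ steps we have \eqref{eq-sketch} with a spare factor $2^n$. This factor pays for gaps whose relative size is polynomial in $n$, much as logarithmic gaps are tolerated for dense percolation in \cite{AEP}. We can therefore start afresh from one short piece of the path near every point of a fine net. Restarting also keeps the Cantor set localized in time, which gives Theorem \ref{thm:main2}.

Section \ref{sec-deterministic} is deterministic. Section \ref{sec-branching} contains the estimates for Brownian excursions and a branching argument in the manner of \cite{CCD,PakesDekking,AEP}. The two are combined in Section \ref{sec-proofs}.

\subsection{Notation}
We write $|A|$ for the diameter of $A$ and $\#A$ for its cardinality. Squares are closed and have sides parallel to the axes. The open and closed discs with centre $z$ and radius $r$ are $D(z,r)$ and $\overline D(z,r)$, and $\DD=D(0,1)$. Discs are open unless stated otherwise, and $cD(z,r)=D(z,cr)$. A \emph{$\delta$-net} of $X\subset\R^2$ is a set $P\subset X$ whose points are at mutual distances at least $\delta$ and which satisfies $\dist(x,P)<\delta$ for all $x\in X$. The $L^b$ norm of a random variable is $\|\cdot\|_b$, and $\tau_r=\inf\{t\colon |B_t|=r\}$. Inequalities between vectors, and sums of a vector and a number, are understood coordinatewise.

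\section{Rigid Cantor sets and balanced squares}\label{sec-deterministic}
We introduce two deterministic structures. Rigid Cantor sets are built from finite sets which satisfy a strong form of \eqref{eq-sketch}, and balanced squares are our way of recognizing such finite sets. We need two standard facts, which are Proposition 10.8 and a special case of Theorem 11.3 in \cite{Heinonen}.

\begin{lemma}\label{lemma-distortion}
    If $f$ is an $\eta$-quasisymmetry on $X$ and $A\subset A'\subset X$ satisfy $0<|A|\leq|A'|<\infty$, then
    \begin{equation*}
        \frac{1}{2\eta(|A'|/|A|)}\leq\frac{|f(A)|}{|f(A')|}\leq\eta\left(\frac{2|A|}{|A'|}\right).
    \end{equation*}
\end{lemma}

\begin{lemma}\label{lemma-power}
    Every quasisymmetry on a connected metric space is an $\eta$-quasisymmetry for some power distortion function $\eta$.
\end{lemma}

Throughout this section, $\eta$ is as in \eqref{eq-power} and $0<\alpha<2$. Put $\eta^+=3^{1/\beta}\eta$. This is again a power distortion function, and $\eta(3t)\leq\eta^+(t)$. Hence, if a map $\varphi$ satisfies
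\begin{equation}\label{eq-bilip}
    \tfrac12|x-y|\leq|\varphi(x)-\varphi(y)|\leq\tfrac32|x-y|
\end{equation}
and $f$ is an $\eta$-quasisymmetry on its image, then $f\circ\varphi$ is an $\eta^+$-quasisymmetry.

\subsection{Rigid Cantor sets}
Let $P\subset\R^2$ be a finite set with at least two points. For a map $f\colon P\to Y$ and $x\in P$, let
\begin{equation*}
    s_f(x)=\min_{y\in P\setminus\{x\}}d_Y(f(x),f(y)).
\end{equation*}
We say that $P$ is \emph{$(\eta,\alpha,\Lambda)$-rigid} if every $\eta$-quasisymmetry $f$ on $P$ satisfies
\begin{equation*}
    \sum_{x\in P}s_f(x)^{\alpha}\geq\Lambda|f(P)|^{\alpha}.
\end{equation*}

Now fix $0<\delta\leq 1/5$, $J\in\N$ and $r_0>0$, and put $r_k=(\delta/(8J))^kr_0$. Let $\E_0$ consist of one closed disc of radius $2r_0$. Given a family $\E_k$ of closed discs of radius $2r_k$, choose for each $Q\in\E_k$
\begin{enumerate}
    \item an $(\eta^+,\alpha,\Lambda)$-rigid set $P_Q$, which is a $\delta r_k$-net of a continuum of diameter at least $r_k$, and
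    \item for each $x\in P_Q$, a closed disc $Q_x\subset Q\cap\overline D(x,\delta r_k/4)$ of radius $2r_{k+1}$.
\end{enumerate}
Let $\E_{k+1}$ be the family of all the discs $Q_x$. Note that
\begin{equation}\label{eq-separation}
    \dist(Q_x,Q_y)\geq\delta r_k/2\qquad\text{for distinct }x,y\in P_Q.
\end{equation}
We call $E=\bigcap_k\bigcup_{Q\in\E_k}Q$ an \emph{$(\eta,\alpha)$-rigid Cantor set} if it arises in this way with
\begin{equation}\label{eq-Lambda}
    \Lambda\geq\big(2\eta(8)\eta(96J)\big)^{\alpha}.
\end{equation}

\begin{proposition}\label{prop-cantor}
    If $E$ is an $(\eta,\alpha)$-rigid Cantor set, then $\dimh f(E)\geq\alpha$ for every $\eta$-quasisymmetry $f$ on $E$.
\end{proposition}
\begin{proof}
    Write $f(Q)$ for $f(E\cap Q)$. Let $Q\in\E_k$, and pick $\varphi(x)\in E\cap Q_x$ for each $x\in P_Q$. Since $\varphi$ moves points by at most $\delta r_k/4$, it satisfies \eqref{eq-bilip}, and
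    \begin{equation}\label{eq-piece-size}
        4r_k\geq|E\cap Q|\geq|\varphi(P_Q)|\geq(1-2\delta-\delta/2)r_k\geq r_k/2.
    \end{equation}
    Rigidity of $P_Q$ and Lemma \ref{lemma-distortion} give
    \begin{equation*}
        \sum_{x\in P_Q}s_{f\circ\varphi}(x)^{\alpha}\geq\Lambda|f(\varphi(P_Q))|^{\alpha}\geq\Lambda(2\eta(8))^{-\alpha}|f(Q)|^{\alpha}.
    \end{equation*}
    Fix $x\in P_Q$. The continuum in (1) has a point at distance exactly $\delta r_k$ from $x$, so there is $y\in P_Q\setminus\{x\}$ with $|x-y|\leq2\delta r_k$. Then $|\varphi(x)-\varphi(y)|\leq3\delta r_k$. By \eqref{eq-piece-size} applied to $Q_x$, some $z\in E\cap Q_x$ satisfies $|\varphi(x)-z|\geq r_{k+1}/4=\delta r_k/(32J)$. It follows that $s_{f\circ\varphi}(x)\leq\eta(96J)|f(Q_x)|$. By \eqref{eq-Lambda} we conclude that
    \begin{equation}\label{eq-superadditive}
        |f(Q)|^{\alpha}\leq\sum_{x\in P_Q}|f(Q_x)|^{\alpha}.
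    \end{equation}

    As in \cite{AEP}, define a probability measure $\mu$ on $E$ by the rule
    \begin{equation*}
        \mu(Q_x)=\frac{|f(Q_x)|^{\alpha}}{\sum_{y\in P_Q}|f(Q_y)|^{\alpha}}\,\mu(Q).
    \end{equation*}
    Induction and \eqref{eq-superadditive} give $\mu(Q)\leq|f(Q)|^{\alpha}/|f(E)|^{\alpha}$ for all $Q\in\bigcup_k\E_k$. Since $f$ is continuous, $\mu$ has no atoms. Let $U\subset E$ have at least two points, and let $k$ be maximal such that some $Q\in\E_k$ contains $U$. Then $|U|\geq\delta r_k/2$ by \eqref{eq-separation}, so Lemma \ref{lemma-distortion} yields
    \begin{equation*}
        \mu(U)\leq\mu(Q)\leq\left(\frac{2\eta(8/\delta)}{|f(E)|}\right)^{\alpha}|f(U)|^{\alpha}.
    \end{equation*}
    The claim follows from the mass distribution principle for the image of $\mu$ under $f$.
\end{proof}

\subsection{Weighted modulus}
Let $V=\{1,\ldots,N\}^2$. A \emph{chain} is a sequence of distinct elements of $V$ in which consecutive elements differ by at most one in each coordinate. A function $\rho\colon V\to[0,\infty)$ is \emph{admissible} if its sum is at least one along every chain from the left side of $V$ to the right side, and also along every chain from the top to the bottom. For $a\in\R^V$, set
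\begin{equation*}
    \Mod(a)=\inf\Big\{\sum_{v\in V}\rho_v^2e^{a_v}\colon\rho\text{ is admissible}\Big\}.
\end{equation*}
This is a continuous function of $a$, non-decreasing in each coordinate. The next lemma is a weighted form of the classical duality for discrete extremal length, compare \cite{Schramm,BDG}.

\begin{lemma}\label{lemma-duality}
    For every $a\in\R^V$ we have $\Mod(a)\Mod(-a)\geq1$.
\end{lemma}
\begin{proof}
    Let $\rho$ and $\rho'$ be admissible. Let $\phi(v)$ be the least sum of $\rho$ along a chain from the left side to $v$. For $0<t<1$, put
    \begin{equation*}
        A_t=\{v\in V\colon\phi(v)-\rho_v<t\leq\phi(v)\}.
    \end{equation*}
    A chain from left to right ends at a point where $\phi\geq1$, and its first element with $\phi\geq t$ belongs to $A_t$. By the Hex theorem \cite{Gale}, a set which meets every chain from left to right contains a chain from top to bottom. Hence $\sum_{v\in A_t}\rho'_v\geq1$. Each $v$ lies in $A_t$ for a set of $t$ of length at most $\rho_v$, so integration in $t$ gives $\sum_v\rho_v\rho_v'\geq1$. By the Cauchy--Schwarz inequality,
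    \begin{equation*}
        \Big(\sum_v\rho_v^2e^{a_v}\Big)\Big(\sum_v(\rho'_v)^2e^{-a_v}\Big)\geq1.\qedhere
    \end{equation*}
\end{proof}

\subsection{Balanced squares}\label{sec-balanced}
Let $q\in\N$, let $L\geq23$ be an odd integer, and set
\begin{equation*}
    N=L^q,\qquad\lambda=\frac{1}{2L^2N},\qquad\Theta=\{j/L\colon j=0,1,\ldots,L^2\}.
\end{equation*}
We use a hierarchy in which squares and discs alternate.
\begin{itemize}
    \item The \emph{discs of a square} $Q$ are the discs inscribed in the $L^2$ congruent subsquares of $Q$.
    \item The \emph{core} of a disc $D$ of radius $R$ is the concentric square $S(D)$ of side $R/L$.
    \item The \emph{blocks} of $D$ are the $N^2$ congruent subsquares $D_v$, $v\in V$, of $S(D)$, indexed according to their position.
\end{itemize}
If $Q$ has side $\ell$, then the blocks of its discs have side $\lambda\ell$.

Fix $X\subset\R^2$. We define two notions by simultaneous recursion on $n$. In both, $H$ is a real number, to be thought of as a height.
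\begin{itemize}
    \item For $n\geq0$, a square $Q$ is \emph{$(n,H)$-balanced} for $X$ if $Q\cap X\neq\emptyset$ and, in the case that $n\geq1$ and $H\geq0$, for every $\theta\in\Theta$ some disc of $Q$ is $(n,H,\theta)$-good.
    \item For $n\geq1$, a disc $D$ is \emph{$(n,H,\theta)$-good} for $X$ if there is $a\in[-L,L]^V$ with $\Mod(\theta a)\geq1$ such that $D_v$ is $(n-1,H+a_v+2)$-balanced for every $v\in V$.
\end{itemize}
By induction, both properties persist when $H$ is decreased or $X$ is enlarged. They depend on $X$ only through which of finitely many squares it meets, so no questions of measurability will arise.

A square of negative height is only required to meet $X$. The following proposition shows that a quasisymmetry cannot take advantage of such squares.

\begin{proposition}\label{prop-balanced}
    Suppose that $q\beta(2-\alpha)\geq4+4/\beta$ and that $L$ is large enough in terms of $\eta$, $\alpha$ and $q$. Then for every $M\geq 6$ there is $n_0$ such that the following holds for all $n\geq n_0$. Let $X\subset\R^2$ be a continuum, and let $Q_0$ be a square of side $\ell_0$ which is $(n,8L^2)$-balanced for $X$, where $6\ell_0\leq|X|\leq M\ell_0$. Then every $\lambda^n\ell_0$-net of $X$ is $(\eta,\alpha,2^n)$-rigid.
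\end{proposition}
\begin{proof}
    Let $\delta=\lambda^n\ell_0$, let $P$ be a $\delta$-net of $X$, and let $f$ be an $\eta$-quasisymmetry on $P$. For a square $Q$ which meets $X$ and has centre $z$ and side $\ell\in[\delta,\ell_0]$, put
    \begin{equation*}
        Q^*=P\cap\overline D(z,5\ell),\qquad\sigma(Q)=|f(Q^*)|.
    \end{equation*}
    Take $x\in Q\cap X$. Since $X$ is connected and $|X|\geq6\ell$, there is $y\in X$ with $|x-y|=3\ell$. The points of $P$ nearest to $x$ and to $y$ lie in $Q^*$, whence
    \begin{equation}\label{eq-star}
        \ell\leq|Q^*|\leq10\ell.
    \end{equation}
    If $Q'$ is another such square, of the same size and touching $Q$, then a point of $P$ nearest to $x$ lies in both $Q^*$ and $(Q')^*$.

    We record the balanced structure as a tree of words in the alphabet $\Gamma=\Theta\times V$. A word $w$ of length $k$ in the tree will carry a number $H_w$ and an $(n-k,H_w)$-balanced square $Q_w$ of side $\lambda^k\ell_0$. The empty word carries $8L^2$ and $Q_0$. If $k=n$ or $H_w<0$, then $w$ is a leaf. Otherwise, for each $\theta\in\Theta$ choose an $(n-k,H_w,\theta)$-good disc $D$ of $Q_w$ and a corresponding array $a$, and for $i=(\theta,v)$ set
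    \begin{equation*}
        Q_{wi}=D_v,\qquad a_{wi}=a_v,\qquad H_{wi}=H_w+a_{wi}+2,\qquad\rho_{wi}=\frac{\sigma(Q_{wi})}{\sigma(Q_w)}.
    \end{equation*}
    We have $Q_{wi}^*\subset Q_w^*$ and $20\lambda\leq L^{-q}$. So \eqref{eq-star} and Lemma \ref{lemma-distortion} give
    \begin{equation}\label{eq-rho-small}
        0<\rho_{wi}\leq\min\{1,C_0L^{-q\beta}\}.
    \end{equation}

    \emph{Step 1: one generation.} Suppose that $w$ is not a leaf. We claim that
    \begin{equation}\label{eq-Psi}
        \Psi_w(t)\coloneqq\sum_{i\in\Gamma}\rho_{wi}^{\alpha}e^{t(a_{wi}+1)}\geq L^3e^t\qquad\text{for all }t\in[0,L].
    \end{equation}
    Let $\ell$ be the side of $Q_w$. Fix $\theta\in\Theta$ with $|t-\theta|\leq1/L$, let $D$ and $a$ be as chosen for $w$ and $\theta$, and abbreviate $\rho_v=\rho_{w(\theta,v)}$. Consider a chain joining opposite sides of $V$, and let $A$ be the union of the sets $D_v^*$ along it. Then $A\subset Q_w^*$ and
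    \begin{equation*}
        |A|\geq(N-11)\lambda\ell\geq\ell/(4L^2).
    \end{equation*}
    Consecutive sets $D_v^*$ intersect, so the sum of $\sigma(D_v)$ along the chain is at least $|f(A)|$. By Lemma \ref{lemma-distortion}, $|f(A)|\geq\sigma(Q_w)/(2\eta(40L^2))$. This shows that $2\eta(40L^2)\rho$ is admissible. Using $|a_v|\leq L$, then \eqref{eq-rho-small}, and finally $\Mod(\theta a)\geq1$, we obtain
    \begin{align*}
        \sum_v\rho_v^{\alpha}e^{ta_v}&\geq e^{-1}(C_0L^{-q\beta})^{\alpha-2}\sum_v\rho_v^2e^{\theta a_v}\\
        &\geq e^{-1}(C_0L^{-q\beta})^{\alpha-2}(2\eta(40L^2))^{-2}=cL^{q\beta(2-\alpha)-4/\beta},
    \end{align*}
    where $c>0$ depends only on $\eta$ and $\alpha$. The last expression is at least $cL^4$, and \eqref{eq-Psi} follows for $L\geq1/c$.

    \emph{Step 2: transition probabilities.} Let $t_w$ be a point where $\Psi_w$ attains its minimum on $[0,L]$. For large $L$, \eqref{eq-Psi} and \eqref{eq-rho-small} give
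    \begin{equation*}
        \Psi_w(L)\geq e^L>(L^2+1)L^{2q}=\#\Gamma\geq\Psi_w(0).
    \end{equation*}
    Thus $t_w<L$, and consequently $\Psi_w'(t_w)\geq0$ and $t_w\Psi_w'(t_w)=0$. In terms of the probability vector
    \begin{equation*}
        p_{wi}=\frac{\rho_{wi}^{\alpha}e^{t_w(a_{wi}+1)}}{\Psi_w(t_w)},\qquad i\in\Gamma,
    \end{equation*}
    these two facts and \eqref{eq-Psi} give
    \begin{equation}\label{eq-three}
        \sum_ip_{wi}(a_{wi}+2)\geq1,\qquad\sum_ip_{wi}t_w(a_{wi}+1)=0,\qquad\rho_{wi}^{\alpha}\geq L^3p_{wi}e^{-t_w(a_{wi}+1)}.
    \end{equation}

    \emph{Step 3: a random line of descent.} Start at the empty word $w_0$, pass from $w$ to $wi$ with probability $p_{wi}$, and stay at a leaf once it is reached. This defines random words $w_0,w_1,\ldots,w_n$.

    At each move, the change $\Delta$ in height satisfies $|\Delta|\leq2L$ and has conditional mean at least one by \eqref{eq-three}. Let $\kappa=1/(4L^2)$. Since $e^{-x}\leq1-x+x^2$ for $|x|\leq1$, the conditional mean of $e^{-\kappa\Delta}$ is at most $1-\kappa+4L^2\kappa^2=1$. Hence
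    \begin{equation*}
        \PP(H_{w_n}<0)\leq\EE e^{-\kappa H_{w_n}}\leq e^{-8L^2\kappa}=e^{-2}<\tfrac14.
    \end{equation*}
    Next, let $\Sigma$ be the sum of $t_w(a_{wi}+1)$ over the moves $w\to wi$ which are made. By \eqref{eq-three}, it is a sum of $n$ martingale differences bounded by $2L^2$. Chebyshev's inequality gives $\PP(\Sigma>4L^2\sqrt n)\leq1/4$.

    So, with probability at least $1/2$, the word $w_n$ has length $n$ and $\Sigma\leq4L^2\sqrt n$. For each word $w$ with these two properties, we multiply the last inequality of \eqref{eq-three} along $w$ and get
    \begin{equation*}
        \sigma(Q_w)^{\alpha}\geq L^{3n}e^{-4L^2\sqrt n}\,\PP(w_n=w)\,\sigma(Q_0)^{\alpha}.
    \end{equation*}
    If $\mathcal W$ denotes the set of words of length $n$ in the tree, it follows that
    \begin{equation}\label{eq-sum-leaves}
        \sum_{w\in\mathcal W}\sigma(Q_w)^{\alpha}\geq\tfrac12L^{3n}e^{-4L^2\sqrt n}\sigma(Q_0)^{\alpha}.
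    \end{equation}

    \emph{Step 4: back to the net.} For $w\in\mathcal W$ pick $x_w\in Q_w^*$. If $y\in Q_w^*$ and $z\in P\setminus\{x_w\}$, then $|x_w-y|\leq10\delta\leq10|x_w-z|$. Therefore $\sigma(Q_w)\leq2\eta(10)s_f(x_w)$.

    Distinct words of $\mathcal W$ with the same sequence of $\Theta$-coordinates carry squares of side $\delta$ with disjoint interiors. Also $Q_w\subset D(x_w,6\delta)$. By comparing areas, each point of $P$ equals $x_w$ for at most $120(L^2+1)^n$ words $w$. Finally, $\sigma(Q_0)\geq|f(P)|/(2\eta(M))$ by Lemma \ref{lemma-distortion}. Thus \eqref{eq-sum-leaves} implies
    \begin{equation*}
        \sum_{x\in P}s_f(x)^{\alpha}\geq\frac{e^{-4L^2\sqrt n}}{240\,(4\eta(10)\eta(M))^{\alpha}}\left(\frac{L^3}{L^2+1}\right)^n|f(P)|^{\alpha}.
    \end{equation*}
    Since $L^3/(L^2+1)>2$, the coefficient exceeds $2^n$ once $n$ is large in terms of $\eta$, $\alpha$, $L$ and $M$.
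\end{proof}

\section{Branching excursions}\label{sec-branching}
We keep the notation of Section \ref{sec-balanced}. The aim of this section is to show that the Brownian trace has balanced squares of every depth, with a probability which does not decay with the depth.

\begin{theorem}\label{thm-balanced}
    For every $q\in\N$ and every large enough odd $L$, there is a square $Q_0$ of side $1/(4LN)$ such that
    \begin{equation*}
        \inf_{n\geq0}\PP\big(Q_0\text{ is }(n,8L^2)\text{-balanced for }B([0,\tau_1])\big)>0.
    \end{equation*}
\end{theorem}

We fix $q$ for the rest of the section. The letter $C$ denotes constants which depend only on $q$ and may change from line to line.

\subsection{Configurations and their heights}
For a disc $D$ and points $x\in D$ and $y\in\partial D$, let $\PP_D^{x,y}$ be the law of Brownian motion started at $x$, stopped on $\partial D$ and conditioned to stop at $y$. For $D=\DD$, this is the Doob transform by the Poisson kernel $\Pi(z,y)=(1-|z|^2)/|y-z|^2$, see \cite{Bass}. In other words, the conditioned process $W$ is strong Markov, and up to a stopping time $\tau$ at which it is still in $\DD$, its law has density $\Pi(W_\tau,y)/\Pi(x,y)$ with respect to Brownian motion. The expected time which it spends in a Borel set $A\subset\DD$ is therefore $\pi^{-1}\int_Ag_{\DD}(x,y;z)\,dz$, where, in complex notation,
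\begin{equation*}
    g_{\DD}(x,y;z)=\frac{\Pi(z,y)}{\Pi(x,y)}\log\left|\frac{1-\bar xz}{x-z}\right|.
\end{equation*}
The ratio of Poisson kernels lies in $[1/9,9]$ when $|x|,|z|\leq1/2$.

For a general disc $D$ we define $g_D$ by translating and scaling $D$ to $\DD$. By Brownian scaling, the formula for the expected time holds with $g_D$ under $\PP_D^{x,y}$. The explicit expression shows that there is an absolute constant $C_1\geq1$ such that, if $D$ has radius $R$, then
\begin{equation}\label{eq-green}
    C_1^{-1}\leq g_D(x,y;z)\leq C_1,\qquad|\nabla_zg_D(x,y;z)|\leq C_1/R
\end{equation}
for all $x\in\partial(\frac12D)$, $y\in\partial D$ and $z\in\frac14D$. Note that $S(D)\subset\frac14D$.

A \emph{configuration} in $D$ is a finite, possibly empty, sequence $\omega=((x_i,y_i))_{i=1}^K$ with $x_i\in\partial(\frac12D)$ and $y_i\in\partial D$. We write $\PP_\omega$ for the law of independent paths $W_1,\ldots,W_K$ with laws $\PP_D^{x_i,y_i}$. The \emph{height} $h(\omega)$ is defined by
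\begin{equation*}
    u_\omega(z)=\sum_{i=1}^Kg_D(x_i,y_i;z),\qquad h(\omega)=\Big(\min_{z\in S(D)}u_\omega(z)\Big)^{1/2}.
\end{equation*}
By \eqref{eq-green},
\begin{equation}\label{eq-K}
    K\leq C_1h(\omega)^2.
\end{equation}
We work with $u_\omega$ rather than $K$ because its mean is exactly preserved from one scale to the next.

Consider a continuous path which starts and ends outside a disc $D$. Its \emph{excursions} in $D$ are defined successively. Each one begins when the path next hits $\partial(\frac12D)$, and ends at the first hit of $\partial D$ after that. There are finitely many, and their endpoints form a configuration in $D$. The following Markov property is standard.

\begin{lemma}\label{lemma-markov}
    Take finitely many disjoint discs with closures in $\DD$, and a point $x\in\DD$ outside them. Let $W$ have law $\PP_{\DD}^{x,y}$, or let it be a Brownian motion from $x$ stopped on $\partial\DD$. Given the endpoints of all excursions of $W$ in these discs, the excursions are independent, and an excursion in $D'$ from $x'$ to $y'$ has law $\PP_{D'}^{x',y'}$.
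\end{lemma}
\begin{proof}
    The discs are disjoint, so the excursions occur one after another. Suppose that one of them begins at $x'$ in $D'$. Given the past, its law has density $\Pi(y',y)/\Pi(x',y)$, or density one in the unconditioned case, with respect to Brownian motion from $x'$ stopped at its exit point $y'\in\partial D'$. The density depends only on the endpoints. Hence, given the past and $y'$, the excursion has law $\PP_{D'}^{x',y'}$. By the strong Markov property, the rest of $W$ depends on the past and on this excursion only through $y'$. The claim follows by applying this to the excursions in turn.
\end{proof}

The \emph{children} of a disc $D$ of radius $R$ are the discs of its blocks. They are $L^{2q+2}$ disjoint discs of radius $\lambda R$ contained in $S(D)$. Under $\PP_\omega$, the excursions of $W_1,\ldots,W_K$ in a child $D'$ define a random configuration $\omega_{D'}$ in $D'$. By Lemma \ref{lemma-markov}, given all these configurations, the families of excursions in different children are independent and have laws $\PP_{\omega_{D'}}$.

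\begin{lemma}\label{lemma-moments}
    Let $W$ have law $\PP_{\DD}^{x,y}$ with $|x|=1/2$, and let $D'$ be a child of $\DD$. Let $(x'_j,y'_j)_{j=1}^{\nu}$ be the endpoints of the excursions of $W$ in $D'$, and put
    \begin{equation*}
        U(z)=\sum_{j=1}^{\nu}g_{D'}(x'_j,y'_j;z),\qquad z\in\tfrac14D'.
    \end{equation*}
    Then $\EE U(z)=g_{\DD}(x,y;z)$ and $\EE\nabla U(z)=\nabla_zg_{\DD}(x,y;z)$. Moreover, for $b=2q+3$,
    \begin{equation*}
        \|U(z)\|_b\leq C\log L,\qquad\|\nabla U(z)\|_b\leq C\lambda^{-1}\log L.
    \end{equation*}
\end{lemma}
\begin{proof}
    We allow, more generally, any starting point $x\notin D'$ with $|x|\leq1/2$. This includes all points of $\partial D'$. Every visit of $W$ to $\frac14D'$ takes place during an excursion. Computing the expected time in a Borel set $A\subset\frac14D'$ directly, and also by Lemma \ref{lemma-markov}, we find that
    \begin{equation}\label{eq-occupation}
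        \int_A\EE U(z)\,dz=\int_Ag_{\DD}(x,y;z)\,dz.
    \end{equation}
    On $\frac14D'$ we have $U\geq\nu/C_1$ and $g_{\DD}(x,y;\cdot)\leq9\log(3/\lambda)$. So there is an integer $k_0\leq C\log L$ such that $\EE\nu\leq k_0/2$, and hence $\PP(\nu\geq k_0)\leq1/2$, for all these starting points. The strong Markov property at the ends of excursions gives $\PP(\nu\geq jk_0)\leq2^{-j}$ for all $j\in\N$. Thus $\|\nu\|_b\leq C\log L$.

    By \eqref{eq-green}, $U\leq C_1\nu$ and $|\nabla U|\leq C_1\nu/\lambda$, which proves the moment bounds. These inequalities also show, by dominated convergence, that $\EE U$ is continuously differentiable with gradient $\EE\nabla U$. The two identities now follow from \eqref{eq-occupation}.
\end{proof}

\subsection{One generation}
The next lemma is where duality meets the Gaussian approximation. It is essential that $p_0$ does not depend on $L$.

\begin{lemma}\label{lemma-onestep}
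    There is an absolute constant $p_0>0$ such that, for every large enough odd $L$, there is $h_0>0$ with the following property. Let $\theta\in\Theta$, and let $\omega$ be a configuration in a disc $D$ with $h(\omega)\geq h_0$. Then there are a random array $a$ and an event of $\PP_\omega$-probability at least $2p_0$, both determined by the configurations $\omega_{D'}$ of the children, such that on this event
    \begin{enumerate}
        \item $\omega_{D'}$ is non-empty for every child $D'$,
        \item $a\in[-L,L]^V$ and $\Mod(\theta a)\geq1$,
        \item for every $v\in V$, at least half of the discs $D'$ of the block $D_v$ satisfy $h(\omega_{D'})\geq h(\omega)+a_v+2$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    We may assume that $D=\DD$. Write $h=h(\omega)$ and suppose that $h\geq L^2$. For a child $D'$, let $U_i$ be the function of Lemma \ref{lemma-moments} associated with $W_i$, and put
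    \begin{equation*}
        F(z)=\frac{u_{\omega_{D'}}(z)-u_\omega(z)}{2h}=\frac1{2h}\sum_{i=1}^K\big(U_i(z)-\EE U_i(z)\big),\qquad z\in\tfrac14D'.
    \end{equation*}
    Let $Z_{D'}$ be the value of $F$ at the centre of $D'$, and let $Z=(Z_{D'})_{D'}$. For any vector $\zeta$ indexed by the children, let $m_v(\zeta)$ be the median of its values over the $L^2$ discs of $D_v$. As $L^2$ is odd, the map $m=(m_v)_{v\in V}$ is well defined. It is continuous and non-decreasing, and it satisfies $m(-\zeta)=-m(\zeta)$ and $m(\zeta+t)=m(\zeta)+t$ for $t\in\R$. We set
    \begin{equation*}
        a=m(Z)-4.
    \end{equation*}

    \emph{Step 1: the heights of the children.} By the Marcinkiewicz--Zygmund inequality, the $L^b$ norm of a sum of $K$ independent centred random variables is at most $C\sqrt K$ times the largest of their $L^b$ norms. With \eqref{eq-K} and Lemma \ref{lemma-moments}, this gives
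    \begin{equation*}
        \|F(z)\|_b\leq C\log L,\qquad\|\nabla F(z)\|_b\leq C\lambda^{-1}\log L.
    \end{equation*}
    The core $S(D')$ has side $\ell=\lambda/L$. Since $b>2$, Morrey's inequality states that
    \begin{equation*}
        \max_{z\in S(D')}|F(z)-Z_{D'}|^b\leq C\ell^{b-2}\int_{S(D')}|\nabla F(z)|^b\,dz.
    \end{equation*}
    The right-hand side has expectation at most $C(L^{-1}\log L)^b$. Let $\mathcal R$ be the event that every child $D'$ satisfies $|Z_{D'}|\leq L/2$ and $|F-Z_{D'}|\leq1$ on $S(D')$. By Markov's inequality and a union bound,
    \begin{equation}\label{eq-regular}
        1-\PP_\omega(\mathcal R)\leq CL^{2q+2}(L^{-1}\log L)^{2q+3}.
    \end{equation}
    This tends to zero as $L\to\infty$, uniformly in $\omega$.

    On $\mathcal R$ we have $(Z_{D'}-2)^2\leq2h$. Hence, for $z\in S(D')\subset S(D)$,
    \begin{equation*}
        u_{\omega_{D'}}(z)=u_\omega(z)+2hF(z)\geq h^2+2h(Z_{D'}-1)\geq(h+Z_{D'}-2)^2.
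    \end{equation*}
    It follows that $h(\omega_{D'})\geq h+Z_{D'}-2>0$. At least half of the discs of $D_v$ have $Z_{D'}\geq m_v(Z)=a_v+4$. So (1) and (3) hold on $\mathcal R$, and also $|a_v|\leq L/2+4\leq L$.

    \emph{Step 2: a common upward shift.} Symmetry will give a bound for $\Mod(\theta m(Z))$. To compensate for subtracting $4$, we need a variable which is positively correlated with all coordinates of $Z$. Let $A_i$ be the event that $W_i$ hits $\overline D(0,1/L)$. Unconditioned Brownian motion from $x_i$ does so before leaving $\DD$ with probability $\log2/\log L$. Hence $\PP_\omega(A_i)\leq9\log2/\log L\leq1/2$ for large $L$. Put
    \begin{equation*}
        \xi=\frac1{2h}\sum_{i=1}^K\big(\mathbf 1_{A_i}-\PP_\omega(A_i)\big).
    \end{equation*}
    All children lie in $D(0,1/L)$, so $U_i=0$ outside $A_i$. If $z$ is the centre of $D'$, we therefore have
    \begin{equation}\label{eq-covariance}
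        \Cov(Z_{D'},\xi)=\frac1{4h^2}\sum_{i=1}^K\big(1-\PP_\omega(A_i)\big)\EE U_i(z)\geq\frac{u_\omega(z)}{8h^2}\geq\frac18.
    \end{equation}
    By \eqref{eq-K}, we also have $\Var\xi\leq C_1^2$.

    \emph{Step 3: the modulus.} Let $8p_0$ be the probability that a standard normal variable exceeds $40C_1$. Fix $L$ so large that Step 2 applies and \eqref{eq-regular} is at most $p_0$. It remains to show that
    \begin{equation}\label{eq-mod-prob}
        \PP_\omega(\Mod(\theta a)\geq1)\geq3p_0
    \end{equation}
    for all $\theta\in\Theta$ whenever $h(\omega)$ is large enough.

    Suppose not. Since $\Theta$ is finite, \eqref{eq-mod-prob} then fails for one $\theta$ along a sequence of configurations with $h\to\infty$. The vector $(Z,\xi)$ has a fixed dimension and a bounded covariance matrix, and after passing to a subsequence we may assume that this matrix converges. The vector is a sum of at most $C_1h^2$ independent centred vectors. By Lemma \ref{lemma-moments}, each has third absolute moment $O(h^{-3})$, with a constant depending only on $L$ and $q$. Lyapunov's central limit theorem shows that $(Z,\xi)$ converges in law to a centred Gaussian vector $(Z^\infty,\xi^\infty)$ with the limiting covariance matrix.

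    By Step 2, $0<\Var\xi^\infty\leq C_1^2$. Let $\chi=\xi^\infty/(\Var\xi^\infty)^{1/2}$, and decompose
    \begin{equation*}
        Z^\infty_{D'}=Z^\circ_{D'}+c_{D'}\chi,\qquad c_{D'}=\Cov(Z^\infty_{D'},\chi).
    \end{equation*}
    Then $Z^\circ$ is a centred Gaussian vector independent of $\chi$, and $c_{D'}\geq1/(8C_1)$ by \eqref{eq-covariance}. The arrays $m(Z^\circ)$ and $-m(Z^\circ)$ have the same law. By Lemma \ref{lemma-duality}, it follows that $\Mod(\theta m(Z^\circ))\geq1$ with probability at least $1/2$. Independently of this, $\chi\geq40C_1$ with probability $8p_0$, and in that case $Z^\infty\geq Z^\circ+5$. Consequently, with probability at least $4p_0$, the vector $Z^\infty$ belongs to the open set
    \begin{equation*}
        \mathcal O=\bigcup_{\zeta^\circ\colon\Mod(\theta m(\zeta^\circ))\geq1}\{\zeta\colon\zeta_{D'}>\zeta^\circ_{D'}+4\text{ for all }D'\}.
    \end{equation*}
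    By the portmanteau theorem, $\PP_\omega(Z\in\mathcal O)\geq3p_0$ far enough along the sequence. But $Z\in\mathcal O$ implies $\Mod(\theta a)\geq1$, because $m$ and $\Mod$ are non-decreasing and $\theta\geq0$. This is a contradiction.
\end{proof}

\subsection{All generations}
A disc is good for a given $\theta$ with a probability which may be small. Each block, however, offers many independent candidates, and this is enough to run an induction.

\begin{proof}[Proof of Theorem \ref{thm-balanced}]
    Let $L$ be so large that Lemma \ref{lemma-onestep} applies and
    \begin{equation}\label{eq-L-choice}
        L^{2q}(L^2+1)(1-p_0)^{L^2/2}\leq p_0.
    \end{equation}
    Let $\omega$ be a configuration in a disc $D$ with $h(\omega)\geq h_0$, and let $X$ be the union of the ranges of $W_1,\ldots,W_K$. We claim that, for all $n\geq1$ and $\theta\in\Theta$,
    \begin{equation}\label{eq-induction}
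        \PP_\omega\big(D\text{ is }(n,h(\omega)-h_0,\theta)\text{-good for }X\big)\geq p_0.
    \end{equation}
    On the event of Lemma \ref{lemma-onestep} every block meets $X$, so the claim holds for $n=1$.

    Assume that it holds for some $n$ and all $D$, $\omega$ and $\theta$. Condition on the configurations of the children, suppose that the event of Lemma \ref{lemma-onestep} occurs, and put $H_v=h(\omega)-h_0+a_v+2$. The disc $D$ is $(n+1,h(\omega)-h_0,\theta)$-good as soon as every $D_v$ is $(n,H_v)$-balanced. If $H_v<0$, this holds because $D_v$ meets $X$.

    If $H_v\geq0$, then at least $L^2/2$ discs $D'$ of $D_v$ satisfy $h(\omega_{D'})-h_0\geq H_v\geq0$. Fix $\theta'\in\Theta$. By Lemma \ref{lemma-markov} and the induction hypothesis, each of these discs is $(n,h(\omega_{D'})-h_0,\theta')$-good for the union of its own excursions with conditional probability at least $p_0$, independently of the others. In that case it is also $(n,H_v,\theta')$-good for $X$. Summing over $v$ and $\theta'$, we see that the conditional probability that some $D_v$ is not $(n,H_v)$-balanced is at most the left-hand side of \eqref{eq-L-choice}. The probability in \eqref{eq-induction} for $n+1$ is thus at least $2p_0-p_0$, and the claim is proved.

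    Now let $D=D((\frac12,0),\frac14)$, and let $Q_0$ be one of its blocks. Let $\omega$ be the configuration formed by the excursions of $B$ in $D$ before time $\tau_1$. By the strong Markov property, the number of these excursions exceeds any given bound with positive probability. So, by \eqref{eq-K}, the event $h(\omega)\geq h_0+8L^2+L$ has positive probability. On this event, Lemma \ref{lemma-markov} and \eqref{eq-induction} show that $D$ is $(n+1,8L^2+L,0)$-good for $B([0,\tau_1])$ with conditional probability at least $p_0$. When it is, $Q_0$ is $(n,8L^2)$-balanced.
\end{proof}

\section{Proofs of Theorems \ref*{thm:main1} and \ref*{thm:main2}}\label{sec-proofs}
Both theorems are consequences of Proposition \ref{prop-cantor} and the next result. It finds rigid Cantor sets in the trace and also controls the times at which they are visited.

\begin{theorem}\label{thm-subsets}
    Let $\eta$ be a power distortion function and $0<\alpha<2$. There is a constant $C_2=C_2(\eta,\alpha)$ such that, almost surely, every non-degenerate interval in $[0,\infty)$ contains a compact set $T$ for which $B(T)$ is an $(\eta,\alpha)$-rigid Cantor set and
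    \begin{equation}\label{eq-time}
        |t-s|^{1/2}\leq C_2|B_t-B_s|\qquad\text{for all }s,t\in T.
    \end{equation}
\end{theorem}
\begin{proof}
    Choose $q$ and then $L$ so that Proposition \ref{prop-balanced} applies to $\eta^+$ and $\alpha$, and so that Theorem \ref{thm-balanced} applies. Let $Q_0$ be the square in that theorem and $\ell_0=1/(4LN)$ its side, and denote the infimum there by $3p$. Choose $t_0$ with $\PP(\tau_2>t_0)\leq p$. Let $n_0$ be given by Proposition \ref{prop-balanced} for $M=2/\ell_0$. For $n\geq n_0$ put
    \begin{equation*}
        \delta=\lambda^n\ell_0,\qquad\Lambda=2^n,\qquad J=n^2,\qquad\varepsilon=\frac{\delta}{8J}.
    \end{equation*}
    The quantity $\eta(96J)$ grows polynomially in $n$, and $\delta^{-2}$ grows exponentially. We can therefore fix $n$ so large that \eqref{eq-Lambda} holds and
    \begin{equation}\label{eq-n-choice}
        9\delta^{-2}(1-p)^J\leq p.
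    \end{equation}

    Let $X=B([0,\tau_1])$, so that $1\leq|X|\leq2$. Define stopping times by $s_1=0$ and
    \begin{equation*}
        s_{j+1}=\inf\big\{t>s_j\colon\dist(B_t,\{B_{s_1},\ldots,B_{s_j}\})\geq\delta\big\}.
    \end{equation*}
    Then $P=\{B_{s_j}\colon s_j\leq\tau_1\}$ is a $\delta$-net of $X$, and $\#P\leq9\delta^{-2}$ by comparing areas. Let $\G_0$ be the event that $\tau_2\leq t_0$ and $Q_0$ is $(n,8L^2)$-balanced for $X$. We have $\PP(\G_0)\geq2p$. By Proposition \ref{prop-balanced}, the net $P$ is $(\eta^+,\alpha,\Lambda)$-rigid on $\G_0$.

    The \emph{piece} of scale $r$ starting at time $s$ is the part of $B$ from time $s$ until it first hits $\partial D(B_s,2r)$. We call $\overline D(B_s,2r)$ the disc of the piece. If $s$ is a finite stopping time, then translation and Brownian scaling turn the piece into a copy of $B|_{[0,\tau_2]}$ which is independent of the past. We say that a piece satisfies an event determined by $B|_{[0,\tau_2]}$ if its rescaled copy does.

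    For each $j$ with $s_j\leq\tau_1$, consider $J$ consecutive pieces of scale $\varepsilon$, the first of which starts at time $s_j$. Call them the \emph{trials} at $B_{s_j}$. Since $2\varepsilon J=\delta/4$, their discs lie in $\overline D(B_{s_j},\delta/4)\subset D(0,2)$. In particular, all trials end before time $\tau_2$. Define recursively
    \begin{equation*}
        \G_{k+1}=\G_0\cap\{\text{at every point of }P,\text{ some trial satisfies }\G_k\}.
    \end{equation*}
    By induction, these events are determined by $B|_{[0,\tau_2]}$ and decrease with $k$. Given the past at time $s_j$, the $J$ rescaled trials at $B_{s_j}$ are independent copies of $B|_{[0,\tau_2]}$. So if $\PP(\G_k)\geq p$, then a union bound over $j$ and \eqref{eq-n-choice} give
    \begin{equation*}
        \PP(\G_{k+1})\geq2p-9\delta^{-2}(1-p)^J\geq p.
    \end{equation*}
    No independence between $\G_0$ and the trials, or between trials at different points, is used here. We conclude that $\G=\bigcap_k\G_k$ has probability at least $p$. There are finitely many trials and the events decrease, so on $\G$ every point of $P$ has a trial which satisfies $\G$.

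    Suppose now that a piece of scale $r_0$ satisfies $\G$. Select a trial satisfying $\G$ at every point of its net, do the same within every selected trial, and continue in this way. The pieces selected in generation $k$ have scale $r_k=\varepsilon^kr_0$ and duration at most $t_0r_k^2$. Their discs and nets meet the requirements (1) and (2) in the construction of a rigid Cantor set, so they define an $(\eta,\alpha)$-rigid Cantor set $E$. Let $T$ be the compact set of times which belong to a selected piece of every generation. The time intervals of the pieces are nested in the same way as their discs, so $B(T)=E$.

    For distinct $s,t\in T$, let $k$ be the last generation in which they belong to the same piece. Then $|t-s|\leq t_0r_k^2$, while $|B_t-B_s|\geq\delta r_k/2$ by \eqref{eq-separation}. This proves \eqref{eq-time} with $C_2=2\sqrt{t_0}/\delta$.

    Finally, fix rationals $0\leq s<t$, and run consecutive pieces of scale $r$ from time $s$ onwards. They satisfy $\G$ independently, each with probability at least $p$. The first one which does ends at time $s+r^2\zeta$, where $\zeta$ is almost surely finite and its law does not depend on $r$. Letting $r\to0$ along a sequence, we see that almost surely $[s,t]$ contains a piece satisfying $\G$. This holds for all rational intervals simultaneously, and the proof is complete.
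\end{proof}

Let $\eta_j(t)=j\max\{t^{1/j},t^j\}$ and $\alpha_j=2-1/j$ for $j\in\N$. Every power distortion function is bounded above by $\eta_j$ for all large $j$. From now on we work on the event of probability one on which the conclusion of Theorem \ref{thm-subsets} holds for all pairs $(\eta_j,\alpha_j)$, and $B$ is locally H\"older continuous with every exponent less than $1/2$.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
    H\"older continuity gives $\dimh B(I)\leq2$. Let $f$ be a quasisymmetry on the connected set $B(I)$. By Lemma \ref{lemma-power}, it is an $\eta_j$-quasisymmetry for all large $j$. By Theorem \ref{thm-subsets}, the set $B(I)$ contains an $(\eta_j,\alpha_j)$-rigid Cantor set $E_j$. Proposition \ref{prop-cantor} gives
    \begin{equation*}
        \dimh f(B(I))\geq\dimh f(E_j)\geq2-1/j
    \end{equation*}
    for all large $j$, and the theorem follows.
\end{proof}

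\begin{proof}[Proof of Theorem \ref{thm:main2}]
    The function $B+\psi$ is H\"older continuous on $I$ with every exponent less than $1/2$, so the connected set $X=(B+\psi)(I)$ has dimension at most two. Let $f$ be a quasisymmetry on $X$. By Lemma \ref{lemma-power}, it has a power distortion function $\eta$. Take any $j$ with $\eta_j\geq\eta^+$, and let $C_2=C_2(\eta_j,\alpha_j)$. Since $\gamma>1/2$, there is a non-degenerate interval $I'\subset I$ so short that
    \begin{equation*}
        |\psi(t)-\psi(s)|\leq\frac{|t-s|^{1/2}}{2C_2}\qquad\text{for all }s,t\in I'.
    \end{equation*}
    Let $T\subset I'$ be given by Theorem \ref{thm-subsets} for $(\eta_j,\alpha_j)$. By \eqref{eq-time}, the path $B$ is injective on $T$, and $|\psi(t)-\psi(s)|\leq\frac12|B_t-B_s|$ for $s,t\in T$. Hence the formula $\varphi(B_t)=B_t+\psi(t)$ defines a map $\varphi\colon B(T)\to X$ which satisfies \eqref{eq-bilip}. It follows that $f\circ\varphi$ is an $\eta_j$-quasisymmetry on $B(T)$, and Proposition \ref{prop-cantor} gives
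    \begin{equation*}
        \dimh f(X)\geq\dimh f(\varphi(B(T)))\geq2-1/j.
    \end{equation*}
    Letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
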